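# Parabolic Multibrot sets as limits of holomorphic motions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Petersen and Roesch proved that the parabolic Mandelbrot set is homeomorphic to the Mandelbrot set. We prove the corresponding theorem in every degree and strengthen it, also in degree two. The homeomorphism extends to the plane. It is the uniform limit of the holomorphic motion of the connectedness loci, and we find the exact region of approach. It has a logarithmic modulus of continuity away from the main component. At every parameter but one it is induced by David conjugacies.

## 1. Introduction

Fix $d\ge2$. Let $f_c(z)=z^d+c$, with filled Julia set $K_c$, and let $M=\{c:K_c\text{ is connected}\}$. Let $H$ be the set of $c$ for which $f_c$ has an attracting fixed point in $\mathbb C$. Its closure $\overline H$ consists of the $c$ with a non-repelling fixed point. For $c\in M$ let $\beta_c$ be the landing point of the ray of angle $0$. It is repelling except at the cusp $c_*=(d-1)d^{-d/(d-1)}$. Put

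$$R(w)=d\,\frac{(w+1)^d+(w-1)^d}{(w+1)^d-(w-1)^d}=w+\frac{d^2-1}{3w}+\cdots,\qquad g_{\lambda,b}=\frac R\lambda+b .$$

The map $g_{\lambda,b}$ has critical points $\pm1$ and fixes $\infty$ with multiplier $\lambda$. Every degree $d$ rational map with two critical points and a marked fixed point of multiplier $\lambda\neq0$ is conjugate to some $g_{\lambda,b}$, and $a=b^2$ is unique.

For $0<|\lambda|<1$ or $\lambda=1$, let $M_\lambda$ be the set of $a$ for which the Julia set is connected. By [Mi], $M_1$ is compact, and $a\notin M_\lambda$ exactly when one component of the basin of $\infty$ contains both critical points. Let $K(g_{1,b})$ be the complement of that basin. For $b=0$ the basin has two components, and we remove only one.

For $\lambda\in\mathbb D$ near $1$, quasiconformal surgery gives a homeomorphism $\Phi_\lambda:M\to M_\lambda$, recalled in §3. We say that $\lambda\to1$ *horocyclically* if $\operatorname{Re}\frac1{1-\lambda}\to+\infty$.

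### Previous results

For $d=2$, Petersen and Roesch [PR] proved Milnor's conjecture that there is a dynamics-preserving homeomorphism $M\to M_1$. They also showed that it is nowhere Hölder on $\partial M$, so that it has no quasiconformal extension. Their proof uses parabolic parapuzzles and Yoccoz's rigidity theorem. It gives no extension to the plane, no convergence of $\Phi_\lambda$, and no modulus of continuity.

Haïssinsky's David surgery [Ha] makes $\beta_c$ parabolic if the critical orbit does not accumulate on it. For $d=2$ this hypothesis fails at almost every point of $\partial M$ for harmonic measure [PR]. In higher degree, related constructions are known for geometrically finite maps [CT, LLM] and for finitely renormalizable polynomials whose cycles are all repelling [LLM]. The lack of David surgery for general polynomials remains a restriction in recent work [LMM].

### The result

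**Theorem.** *Let $d\ge2$.*

**(A)** *As $\lambda\to1$ horocyclically, $\Phi_\lambda$ converges uniformly on $M$ to a homeomorphism $\Phi:M\to M_1$, holomorphic in the interior.*

**(B)** *$\Phi$ extends to an orientation-preserving homeomorphism of $\mathbb C$.*

**(C)** *Let $c\in M$ and $b^2=\Phi(c)$. There is an orientation-preserving homeomorphism $h$ of the sphere, conformal on $\operatorname{int}K_c$, that conjugates $f_c|K_c$ to $g_{1,b}|K(g_{1,b})$ and sends $\beta_c$ to $\infty$. If $c\ne c_*$, then $h$ can be taken to be a David homeomorphism with $\bar\partial h=0$ a.e. on $K_c$.*

**(D)** *For each compact $N\subset M\setminus\overline H$ there are $C,\gamma>0$ such that, for $c,c'\in N$ and large $\operatorname{Re}\frac1{1-\lambda}$,*

$$|\Phi_\lambda(c)-\Phi(c)|\le C\Big(\operatorname{Re}\frac1{1-\lambda}\Big)^{-\gamma},\qquad |\Phi(c)-\Phi(c')|\le C\log^{-\gamma}\Big(e+\frac1{|c-c'|}\Big).$$

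*The second estimate fails for every $\gamma>1$ near every point of $\partial M$.*

**(E)** *Let $\lambda_n\to1$ in $\mathbb D$. Then $M_{\lambda_n}\to M_1$ in the Hausdorff metric if and only if $\lambda_n\to1$ horocyclically.*

*For $d=2$, $\Phi$ is the Petersen–Roesch homeomorphism.*

To my knowledge, the existence of a homeomorphism is new for $d\ge3$. The convergence in (A), parts (B) and (E), the upper bounds in (D), and the David property without a recurrence hypothesis are new also for $d=2$. The proof does not use the theorem of [PR].

The main new step is an area estimate near $\beta_c$ (§2). It uses a first-entry decomposition, as in the Lyubich–Shishikura theorem on Julia sets of zero area. The use of David maps follows Haïssinsky. The tiles in §4 and the lower bound in (D) are adapted from [PR].

### Results used

We write $|A|$ for area and $\operatorname{Dil}$ for pointwise dilatation. Statements about dilatation hold almost everywhere. Positive constants $C,\gamma$ may change from line to line. An orientation-preserving homeomorphism of $\mathbb C$ is *$r$-principal* if it is conformal on $|z|>r$ and equals $z+O(1/z)$. Besides the $\lambda$-lemma, Słodkowski's extension theorem and textbook dynamics, we use the following.

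* **(T1) Gluing** [DH, EM]. Take $K$-quasiconformal self-maps of disjoint simply connected hyperbolic domains, each the identity on the ideal boundary. Extended by the identity, they form a $K$-quasiconformal map of the sphere, with $\bar\partial=0$ a.e. off the domains.
* **(T2) Area distortion** [AIM, §13.1]. An $r$-principal $K$-quasiconformal map satisfies $|h(A)|\le K\pi r^2(|A|/\pi r^2)^{1/K}$ for $A\subset\{|z|\le r\}$.
* **(T3) David maps** [Da, Tu], [AIM, §20.4]. Fix $r,C_0,\gamma_0$. Consider the $r$-principal homeomorphisms $h\in W^{1,1}_{\rm loc}$ with $|\{\operatorname{Dil}h>x\}|\le C_0e^{-\gamma_0x}$ for $x\ge1$.
  * Every sequence of them has a subsequence converging uniformly to a David homeomorphism. If the Beltrami coefficients converge a.e., the limit map has the limit coefficient.
  * Uniformly in the class, $|h(A)|\le C\log^{-\gamma}(e+1/|A|)$ for $A\subset\{|z|\le r\}$.
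  * A David homeomorphism and its inverse preserve null sets, and the inverse lies in $W^{1,2}_{\rm loc}$.
* **(T4) Yoccoz inequality** [Pe, Theorem C]. Let a rational map be conjugate to a Blaschke product $B$ on a simply connected invariant basin. Let a repelling point of period $k$ have a periodic access from that basin with rotation number $p/q$ in lowest terms. Then its multiplier has a logarithm within $\frac{2k}q\log\max_{\partial\mathbb D}|B'|$ of $2\pi ip/q$.
* **(T5) Rays** (see [EMS]). For $c\in M$, periodic rays land at repelling or parabolic points, and every repelling periodic point receives a periodic ray. A periodic ray landing at a repelling point moves holomorphically, with its landing point, under perturbation of $c$. The rays at a parabolic fixed point of multiplier $\neq1$ form one cycle.
* **(T6) Isotopies** [OT]. An isotopy of a planar continuum starting at the identity extends to an isotopy of the plane starting at the identity.
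* **(T7) Hedgehogs.** If $f_c$ has an irrationally indifferent fixed point, then it is injective on the closure of its critical orbit. This follows from [DL] for $d=2$ and from [DLZ, Theorem A] for $d\ge3$. Unicritical maps belong to the Zakeri class of [DLZ], being limits of unicritical maps of bounded type.

The preprint results (T7) are needed only for part (C), and only when $f_c$ has an irrationally indifferent fixed point.

## 2. The area estimate

Call $N$ *tame* if it is a compact subset of $M\setminus\overline H$ or a single point of $\overline H\setminus\{c_*\}$.

**Proposition 1.** *For tame $N$ there are $C,\gamma>0$ such that, for $c\in N$ and $0<r<1$,*

$$\big|\{z:\ |f_c^k(z)-\beta_c|<r\text{ for some }k\ge0\}\big|\le Cr^\gamma .$$

Write $f=f_c$, and let $G$ be its Green function.

**Lemma 2.** *Let $c\in M$, and let $\alpha$ be a repelling fixed point with nonzero rotation number. Let $\Gamma$ be the union of $\alpha$ and its rays, and let $V_0$ be the component of $\{G<1\}\setminus\Gamma$ containing $0$. Then every other fixed point lies in a component $V_1$ of $f^{-1}(V_0)$ such that $\overline{V_1}\subset V_0$ and $f:V_1\to V_0$ is conformal. In particular $c\notin\overline H$.*

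*Proof.* We have $c\ne\alpha$, since otherwise $\alpha=0$. So $f^{-1}(\Gamma)$ is the disjoint union of the sets $\omega\Gamma$ with $\omega^d=1$.

The sector of $\mathbb C\setminus\Gamma$ containing $c$ has connected preimage. This preimage lies in the sector $S$ containing $0$ and touches every $\omega\alpha$. Every other component $W$ of $\mathbb C\setminus f^{-1}(\Gamma)$ maps conformally onto a sector and has its boundary in one $\omega\Gamma$. If $\omega\neq1$, then $\overline W\subset S$.

A fixed point other than $\alpha$ lies in a component $W$ with $W\subset f(W)$. This component does not touch $\alpha$, because $f$ rotates the sectors there. Hence $\overline W\subset S=f(W)$. Take $V_1=W\cap\{G<1/d\}$. The fixed point is repelling by the Schwarz lemma. ∎

Conversely, if $c\in M\setminus\overline H$, there are $d$ repelling fixed points and only $d-1$ fixed rays. So such an $\alpha$ exists.

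**Lemma 3.** *Let $\phi:L\to V$ be a proper holomorphic map of degree at most $d$ between bounded simply connected domains, and let $B\subset V$ be measurable. Suppose every point of $V$ is within hyperbolic distance $D$ of the centre of a hyperbolic $\eta$-ball contained in $B$. Then $|\phi^{-1}(B)|\ge\delta|L|$, where $\delta=\delta(d,D,\eta)>0$.*

*Proof.* Given $x\in L$, choose such a centre $y$ for $\phi(x)$. Uniformize both domains so that $x=0$ and $y=0$. Then $\phi$ is a Blaschke product, so it has a zero $x'$ with $|x'|\le|\phi(0)|^{1/d}$. Thus $x'$ is within distance $D'(d,D)$ of $x$, and the $\eta$-ball about $x'$ lies in $\phi^{-1}(B)$.

Take a maximal disjoint family of $\eta$-balls in $\phi^{-1}(B)$. The concentric balls of radius $D'+2\eta$ cover $L$. By Koebe's theorem, each has Euclidean area comparable to that of the corresponding $\eta$-ball. ∎

*Proof of Proposition 1.* First let $c\in M$ range over a small neighbourhood of $c_0\in M\setminus\overline H$. Take $\alpha,\Gamma,V_0$ and $V_1\ni\beta_c$ from Lemma 2. They move continuously with $c$.

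Let $V_n\ni\beta_c$ be the $n$-th conformal pullback of $V_0$. Let $A_n$ be the set of points whose orbit meets $V_n$. The set $\Gamma^+=\Gamma\cup\{G\ge1\}$ is forward invariant, contains $\partial V_0$, and misses $\overline{V_1}$.

*Step 1. There is $\varepsilon\in(0,1)$, uniform near $c_0$, such that*

$$|z-y|\ge\varepsilon|z-\alpha|\qquad(z\in A_1,\ y\in\Gamma^+).\tag{1}$$

Otherwise there are $c_j\to c_0$ and corresponding points with $|z_j-y_j|=o(|z_j-\alpha|)$. Near $\alpha$, the map is linear in a coordinate depending continuously on $c$, and it sends $A_1$ into $A_1$. After iterating, we may therefore assume that $z_j$ stays away from $\alpha$.

Along a subsequence, $z_j$ and $y_j$ tend to a point $y\in\Gamma^+\setminus\{\alpha\}$ for the parameter $c_0$. The orbit of $y$ avoids $\overline{V_1}$ and reaches $\{G>1\}$ in finite time. The same then holds for $z_j$ when $j$ is large. This contradicts $z_j\in A_1$.

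*Step 2. The set $B=V_0\setminus A_1$ satisfies the hypothesis of Lemma 3 in $V_0$, uniformly.*

Put $\varrho(z)=\operatorname{dist}(z,\partial V_0)$. If $\varrho(z)\le\frac\varepsilon4|z-\alpha|$, then by (1) the disc $D(z,\varrho(z)/2)$ lies in $B$. It contains a hyperbolic ball about $z$ of absolute radius.

From any other $z\in V_0$, move along the circle centred at $\alpha$ until $\varrho=\frac\varepsilon4|z-\alpha|$. This happens because the circle meets $\partial V_0$. The hyperbolic density is at most $2/\varrho$, so the path has hyperbolic length at most $16\pi/\varepsilon$.

*Step 3. We have $|A_{n+1}|\le(1-\delta)|A_n|$.*

Since $\Gamma^+$ is forward invariant, any two pullbacks of $V_0$ are nested or disjoint. Hence $A_n$ is a disjoint union of pullbacks $L$ of $V_n$, on each of which the first entry time $k$ into $V_n$ is constant.

The sets $L,\dots,f^{k-1}(L)$ have different entry times, so at most one of them contains $0$. Thus $f^{k+n}:L\to V_0$ has degree at most $d$.

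Suppose $x\in L$ and $f^{k+n}(x)\in B$. The orbit of $x$ misses $V_n$ before time $k$, and misses $V_1$ from time $k+n$ on. A visit to $V_{n+1}$ at an intermediate time would force $f^{k+n}(x)\in V_1$. So $x\notin A_{n+1}$. Apply Lemma 3 to each $L$ and sum.

By Koebe's theorem, $V_n$ contains a disc about $\beta_c$ of radius $C^{-1}|f'(\beta_c)|^{-n}$. This proves the proposition on compact subsets of $M\setminus\overline H$.

Now let $c\in\overline H\setminus\{c_*\}$, and let $P$ be the closure of the critical orbit. Then $\beta_c\notin P$. This is clear in the attracting and parabolic cases. In the irrational case, if $P$ contained the repelling point $\beta_c$, it would contain another preimage of $\beta_c$, contrary to (T7).

So all inverse branches $\phi$ of all iterates are univalent on a disc about $\beta_c$. That disc contains a small escaping disc whose iterated preimages are disjoint. Koebe's theorem gives $\sum_\phi|\phi'(\beta_c)|^2<\infty$, and the estimate follows with $\gamma=2$. ∎

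## 3. The holomorphic motion

For $t\in H$ let $U_t=\operatorname{int}K_t$, a quasidisc. A quasiconformal homeomorphism $u:\mathbb D\to U_t$ is *admissible* if $u(0)=0$ and $u(e^{2\pi i\theta})$ is the landing point of the ray of angle $\theta$, for every $\theta$.

For $c\in M$ let $\varphi_c:\widehat{\mathbb C}\setminus K_c\to\mathbb D$ be the Böttcher map with $\varphi_c(z)\sim1/z$. Let $h$ be a quasiconformal homeomorphism of the sphere whose Beltrami coefficient is $0$ on $K_c$ and is that of $u\circ\varphi_c$ elsewhere. Then $\zeta=h\circ(u\circ\varphi_c)^{-1}$ is conformal on $U_t$. Define the *mating*

$$F=h f_ch^{-1}\ \text{ on }h(K_c),\qquad F=\zeta f_t\zeta^{-1}\ \text{ elsewhere}.$$

By (T1), the pair $(h|K_c,\zeta)$ is independent of $u$, up to a Möbius map. We may choose $u$ to conjugate $z^d$ to $f_t$ near the circle. Then $h$ is a hybrid conjugacy near $K_c$, and $F$ is rational.

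The critical points of $F$ are $c_1=\zeta(0)$ and $c_2=h(0)$. The critical values are $v_1=\zeta(t)$ and $v_2=h(c)$. Put

$$X(c,t)=\frac{(v_1-c_1)(v_2-c_2)}{(v_1-v_2)(c_1-c_2)} .$$

For $t\neq0$, mark the attracting fixed point in $\zeta(U_t)$. Its multiplier $\lambda$ is that of the attracting fixed point of $f_t$. Since $g_{\lambda,b}(\pm1)=b\pm d/\lambda$, the parameter of $F$ is

$$a(c,t)=(d/\lambda-1)^2+4dX(c,t)/\lambda.\tag{2}$$

The following facts are standard.

**Lemma 4.** *The maps $c\mapsto -X(c,t)/t$ form a holomorphic motion of $M$ over $H$ based at $t=0$. For $t\ne0$, the map $a(\cdot,t):M\to M_\lambda$ is a homeomorphism, holomorphic in the interior. Mating preserves the multipliers of non-repelling cycles of $f_c$.*

*Proof.* By Słodkowski's theorem, choose $u$ holomorphic in $t$, with $u=\mathrm{id}$ at $t=0$. Normalize $h$ to fix $0,1,\infty$. Then $h$ and $\zeta$ depend holomorphically on $t$. As $t\to0$ we have $1/v_1=t+O(t^2)$ and $v_2\to c$. So $-X/t$ is holomorphic in $t$, with value $c$ at $0$.

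If $a(c,t)=a(c',t)$, we may assume that the two marked matings are equal. Then $\zeta^{-1}\zeta'$ is an automorphism of $U_t$ fixing $0$ and $t$, so $\zeta=\zeta'$. Thus $h'^{-1}h$ is conformal a.e. and equals $\varphi_{c'}^{-1}\varphi_c$ near $\infty$. Hence $c=c'$. The $\lambda$-lemma now gives continuity in $c$.

For a map in $M_\lambda$, the basin of $\infty$ is conformally conjugate to $U_t$, by lifting Koenigs coordinates. Douady–Hubbard straightening reverses the construction and gives surjectivity.

Near an interior point $c_0\ne0$, extend the motion $\varphi_c^{-1}\varphi_{c_0}$, together with $0\mapsto0$ and $c_0\mapsto c$, to a motion $m_c$ of the sphere. The Beltrami coefficient of $h\circ m_c$ is holomorphic in $c$, and hence so is $X$. The point $c=0$ is removable.

Attracting multipliers are preserved because $h$ is conformal in $\operatorname{int}K_c$. An indifferent multiplier is a holomorphic function of $t$ of modulus one, so it is constant. ∎

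For $\operatorname{Re}\tau>0$ put

$$\lambda=e^{-1/\tau},\qquad t(\tau)=y-y^d,\quad\text{where }y=d^{-1/(d-1)}e^{-1/((d-1)\tau)}.$$

Write $a_\tau(c)=a(c,t(\tau))$. For $\lambda$ near $1$, using the principal logarithm, this is the map $\Phi_\lambda$. Horocyclic convergence means $\operatorname{Re}\tau\to\infty$, since $\frac1{1-\lambda}=\tau+O(1)$. The letter $T$ always denotes a real value of $\tau$.

## 4. Admissible maps of controlled dilatation

Let $S_r=\{|s|\le r\}\cup[0,\infty)$. Fix a locally quasiconformal homeomorphism $E$ of $\mathbb C$, commuting with complex conjugation, such that

$$E(s)=e^s\ \text{ on }S_2,\qquad E(s)=e^{|s|}s/|s|\ \text{ for }|s|\ge3.$$

It is obtained by interpolating in the upper half-annulus and reflecting. We have $\operatorname{Dil}E(s)\le C(1+|s|)$, and $E(-s_0)=0$ for some $s_0\in(2,3)$.

For $T\ge1$ put $E_T(s)=E(s/T)$. For $|s|\ge3T$, the map $E_T\circ E^{-1}$ is the radial stretch $w\mapsto w|w|^{1/T-1}$ at $w=E(s)$. Therefore

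$$\operatorname{Dil}E_T(s)\le C(1+|s|/T),\qquad \operatorname{Dil}(E_T\circ E^{-1})(E(s))\le C\min(1+|s|,T).\tag{3}$$

**Lemma 5.** *For non-real $\tau$ with $\operatorname{Re}\tau\ge1$ there is a homeomorphism $E_\tau$ of $\mathbb C$ such that $E_\tau(s)=e^{s/\tau}$ on $S_{\operatorname{Re}\tau}$, the map $E_\tau\circ E^{-1}$ is quasiconformal, and $\operatorname{Dil}E_\tau(s)\le C(1+|s|)^4$ with $C$ independent of $\tau$.*

The maps $E_T$ also have these properties.

*Proof.* The map $s\mapsto e^{s/\sigma}$ is injective on $S_r$ when $\operatorname{Re}\sigma>r/2$. So it defines a holomorphic motion over that half-plane.

Put $r_j=2^j\operatorname{Re}\tau$, and let $J\ge0$ be least with $r_J\ge|\operatorname{Im}\tau|$. Put $\sigma_j=r_j+i\operatorname{Im}\tau$ for $j\le J$, and $\sigma_{J+1}=r_J$. The hyperbolic distance from $\sigma_j$ to $\sigma_{j+1}$ in $\{\operatorname{Re}\sigma>r_j/2\}$ is at most $2$. By Słodkowski's theorem there is an $8$-quasiconformal map $\Theta_j$ of $\mathbb C$ with

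$$\Theta_j(e^{s/\sigma_{j+1}})=e^{s/\sigma_j}\qquad(s\in S_{r_j}).$$

Set $E_\tau=\Theta_0\circ\dots\circ\Theta_J\circ E_{r_J}$. On $S_{r_j}$, the composition $\Theta_j\circ\dots\circ\Theta_J\circ E_{r_J}$ equals $e^{s/\sigma_j}$. Hence $\operatorname{Dil}E_\tau\le8^j$ on $|s|<r_j$. For $|s|\ge r_J$, the dilatation is at most $8^{J+1}C(1+|s|)$. Since $r_j\ge2^j$, the bound follows. ∎

**Proposition 6.** *There are a measurable function $\ell:\mathbb D\to[0,\infty)$, a function $r:[1,\infty)\to(0,1)$ with $r(x)\to1$ as $x\to\infty$, and admissible maps $u_\tau:\mathbb D\to U_{t(\tau)}$ for $\operatorname{Re}\tau\ge2$, with the following properties for all $T\ge2$.*

1. *If $\ell(z)\ge C$, then some $z^{d^k}$ is within hyperbolic distance $C$ of $\exp(-d^{-\ell(z)})$.*
2. *On a fixed neighbourhood of $0$, we have $\ell<1$ and every $u_\tau$ is conformal.*
3. *$\operatorname{Dil}u_T\le C\min(1+\ell,T)$.*
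4. *Let $\operatorname{Re}\tau\ge T^2$. The dilatation of $u_\tau\circ u_T^{-1}$ at $u_T(z)$ is $1$ if $\ell(z)<T$, and is at most $C(\ell(z)/T)^9$ otherwise.*
5. *$u_\tau(r(n))=f_{t(\tau)}^n(0)$ for integers $1\le n\le\operatorname{Re}\tau$. The attracting fixed point of $f_{t(T)}$ is $u_T(r(s_0T))$.*

*Proof.* **Tiles.** Write $t_1=t(1)$, $p=f_{t_1}$ and $U=U_{t_1}$. Let $y_0<y_1$ be the positive fixed points of $p$. Let $\kappa:U\to\mathbb C$ be the Koenigs map with $\kappa\circ p=\kappa/e$ and $\kappa(0)=1$. It maps $[0,y_1)$ decreasingly onto $(-\infty,1]$.

Let $\iota(y)=(y-t_1)^{1/d}$, with the principal root. The local inverse $\xi$ of $\kappa$ at $y_0$ extends univalently to $\mathbb C\setminus[1,\infty)$ by $\xi(w)=\iota^n\xi(e^{-n}w)$. Its image $\Delta$ lies in the sector $|\arg y|<\pi/d$, and $p(\Delta)=\Delta\setminus(0,t_1]$.

The *tiles* are $\Delta$ and the components of $p^{-k}(\omega\Delta)$, where $k\ge0$, $\omega^d=1$ and $\omega\ne1$. The first entry time into $\Delta$ shows that they are disjoint and cover $U$ up to a null set. For $\omega\neq1$, the set $\omega\Delta$ misses the postcritical set. So each tile has a conformal chart

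$$\chi=\kappa\circ p^k=e^{-k}\kappa$$

onto $\mathbb C\setminus[1,\infty)$, with $k=0$ for $\Delta$. On the tile, $p^{k+1}=\xi(\chi/e)$.

Choose an admissible $u_1:\mathbb D\to U$ that commutes with complex conjugation, is conformal near $0$, and conjugates $z^d$ to $p$ near the circle. Such a map is obtained by pulling back a symmetric diffeomorphism of fundamental annuli and filling in. Define

$$\ell=|E^{-1}\circ\chi\circ u_1|,\qquad r(x)=u_1^{-1}\xi(E(-x)),$$

with $\ell=0$ where $\chi\circ u_1$ is undefined.

**The maps.** Let $P_\tau(w)=w|w|^{1/\tau-1}$. The Beltrami coefficient of $P_\tau\circ\kappa$ is $p$-invariant. Extend it by zero and integrate it to a map $\theta_\tau$, with $\theta_\tau(0)=0$ and $\theta_\tau(y)\sim y$ at infinity.

Then $\theta_\tau p\theta_\tau^{-1}$ has the form $f_t$ and has multiplier $e^{-1/\tau}$. By continuity in $\tau$, we get $t=t(\tau)$. Since $\theta_\tau$ respects Böttcher coordinates, $\theta_\tau\circ u_1$ is admissible.

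The map $P_\tau^{-1}E_\tau E^{-1}$ is quasiconformal and fixes $[1,\infty)$ pointwise. Apply it in the chart of every tile, and extend by the identity. By (T1) this gives a quasiconformal map $\Xi_\tau$. Put

$$u_\tau=\theta_\tau\circ\Xi_\tau\circ u_1 .$$

This map is admissible. On each tile, $\theta_\tau\Xi_\tau$ has the Beltrami coefficient of $E_\tau E^{-1}\chi$.

**Properties 2–5.** Near $0$ only the tiles $\omega\Delta$ occur, and $\chi$ is near $1=E(0)$. This gives property 2. Property 3 follows from (3).

The dilatation in property 4 is at most $\operatorname{Dil}E_\tau(s)\cdot\operatorname{Dil}E_T(s)$, where $|s|=\ell(z)$. Both factors are $1$ if $|s|<T$, and the first is $1$ if $|s|<T^2$. If $|s|\ge T^2$, then $|s|^4\le(|s|/T)^8$. So Lemma 5 and (3) give property 4.

Property 5 follows from $P_\tau^{-1}E_\tau(-n)=e^{-n}$ and $E_T(-s_0T)=0$.

**Property 1.** Let $Z$ be the closure of $\xi(\{e\le|w|\le e^2\}\setminus[1,\infty))$. It is compact in $U$. It misses $(-\infty,y_0]$, because it lies in the closed sector and $0\le\kappa\le1$ on $[0,y_0]$. The map $\iota$ sends $\mathbb C\setminus(-\infty,y_0]$ into itself and has the attracting fixed point $y_1$. Thus $\iota^n(Z)\to y_1$.

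Near $1$, the map $u_1^{-1}\iota u_1$ is $z^{1/d}$. So $u_1^{-1}\iota^n(Z)$ stays within bounded hyperbolic distance of $\exp(-d^{-n})$.

If $n=\lfloor\ell(z)\rfloor$ is large, then $p^{k+1}(u_1(z))\in\iota^{n-2}(Z)$. Since $u_1$ is a conjugacy on a backward invariant collar of the circle, this point equals $u_1(z^{d^{k+1}})$. ∎

For later use, note that $\xi_\tau=\theta_\tau\circ\xi\circ P_\tau^{-1}$ is conformal on the complement of the spiral $\{e^{s/\tau}:s\ge0\}$. It satisfies

$$f_{t(\tau)}(\xi_\tau(w))=\xi_\tau(\lambda w),\qquad \xi_\tau(\lambda)=t(\tau).\tag{4}$$

## 5. Convergence on tame sets

Let $c$ range over a tame set $N$. All constants in this section are uniform on $N$.

Construct the mating $F_\tau$ using $u_\tau$. By property 2, we can normalize the corresponding map $h_\tau$ to be $r_0$-principal, with $r_0$ fixed. Put $\ell_c=\ell\circ\varphi_c$ off $K_c$, and $\ell_c=0$ on $K_c$.

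The point of potential $d^{-L}$ on the ray of angle $0$ is within $Ce^{-\gamma L}$ of $\beta_c$. By Koebe's theorem, for large $L$ the same holds for points at bounded hyperbolic distance from it. Property 1 and Proposition 1 therefore give

$$|\{\ell_c\ge L\}|\le Ce^{-\gamma L}\qquad(L\ge1).\tag{5}$$

By property 3, all the maps $h_T$ lie in one class of the kind described in (T3).

**Proposition 7.** *If $\operatorname{Re}\tau\ge T^2$, then $\|h_\tau-h_T\|_\infty\le CT^{-\gamma}$.*

*Proof.* Let $v=h_T\circ h_\tau^{-1}$, a $2r_0$-principal map. For $j\ge1$ let $m_j=|h_T(\{\ell_c\ge jT\})|$. We have $|\bar\partial v|^2\le\operatorname{Dil}v\cdot\operatorname{Jac}v$. A change of variables and property 4 give

$$\int|\bar\partial v|^2\le\int_{h_T(\{\ell_c\ge T\})}\operatorname{Dil}(v^{-1})\le C\sum_{j\ge1}j^9m_j .$$

By (5) and (T3), $m_j\le CT^{-\gamma}$. Since $h_T$ is $CT$-quasiconformal, (5) and (T2) give $m_j\le CTe^{-\gamma j}$. Take a geometric mean of these bounds with small weight on the second. This gives $m_j\le CT^{-\gamma}e^{-\gamma j}$ with a smaller $\gamma$. Hence

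$$\epsilon:=\|\bar\partial v\|_2\le CT^{-\gamma}.$$

The function $w=v-\mathrm{id}$ is the Cauchy transform of $\bar\partial v$, and $\|\partial w\|_2=\epsilon$. So on any disc $D(z,2\eta)$,

$$\int(|w|+|Dw|)\le C\eta\epsilon.$$

There is therefore a circle about $z$, of radius between $\eta$ and $2\eta$, on which $|w|\le C\epsilon(1+1/\eta)$. Since $v$ is an open map,

$$|v(z)-z|\le2\eta+C\epsilon(1+1/\eta).$$

Take $\eta=\sqrt\epsilon$. ∎

Thus $h_\tau$ converges uniformly, at rate $(\operatorname{Re}\tau)^{-\gamma}$, to a map $h$. By property 4, the Beltrami coefficients of $h_T$ converge a.e. as $T\to\infty$ through integers. By (T3), $h$ is a David homeomorphism with $\bar\partial h=0$ a.e. on $K_c$.

Put $x_n=\varphi_c^{-1}(r(n))$. By property 5,

$$X(c,t(\tau))=-\frac{h_\tau(c)-h_\tau(0)}{h_\tau(x_1)-h_\tau(c)}.$$

For large $\operatorname{Re}\tau$ the denominator is bounded away from zero, by the compactness in (T3). By (2), $a_\tau(c)$ converges to a limit $\Phi(c)$, and

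$$|a_\tau(c)-\Phi(c)|\le C(\operatorname{Re}\tau)^{-\gamma}.\tag{6}$$

**Proposition 8.** *For $c\in N$ we have $\Phi(c)\in M_1\setminus\{0\}$, and (C) holds.*

*Proof.* The map $F_T$ is determined by its critical points, its critical values and its fixed point $h_T(\beta_c)$. Since $h$ is a homeomorphism, $F_T$ converges to a bicritical map $F$ of degree $d$, and $Fh=hf_c$ on $K_c$.

By property 5, the marked attracting fixed point tends to $h(\beta_c)$. So $h(\beta_c)$ has multiplier $1$, and $F$ with this marking has parameter $\Phi(c)$. Also $F^n(\infty)=h(x_n)\to h(\beta_c)$.

Each point of $h(K_c)$ has all its $F$-preimages in $h(K_c)$. Hence $\Omega=\widehat{\mathbb C}\setminus h(K_c)$ is an invariant domain. It contains $\infty$, so it lies in a component of the parabolic basin. Periodic points are dense in $\partial\Omega$, so $\Omega$ is that whole component. It omits the critical point $h(0)$, so $\Phi(c)\in M_1$.

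If $\Phi(c)=0$, the orbit of $h(0)$ would converge to $h(\beta_c)$ without hitting it. This is impossible because $\beta_c$ is repelling. Composing $h$ with a Möbius map gives (C). ∎

**Proposition 9.** *$\Phi$ is injective on $M\setminus\overline H$.*

*Proof.* Suppose $\Phi(c)=\Phi(c')$, and use primes for the objects attached to $c'$. A Möbius map $m$ conjugates $F$ to $F'$ and sends $\Omega$ to $\Omega'$. Let $\psi=\varphi_{c'}^{-1}\varphi_c=z+O(1/z)$.

The maps $h'_T\psi h_T^{-1}$ are conformal, and hence so is their limit $h'\psi h^{-1}:\Omega\to\Omega'$. This limit agrees with $m$ at the critical point and at the critical value, so it equals $m$. It is $z+O(1/z)$, so $m=\mathrm{id}$.

Put $w=h^{-1}-h'^{-1}$. By (T3), $w\in W^{1,2}_{\rm loc}$. Near $\infty$ it is holomorphic and $O(1/z)$. Therefore

$$\int|\partial w|^2=\int|\bar\partial w|^2<\infty.$$

On $\Omega$ we have $w=(\mathrm{id}-\psi)\circ h^{-1}$. Off $\Omega$ we have $\bar\partial w=0$ a.e. Thus $\bar\partial w=\nu\,\partial w$ with $|\nu|<1$ a.e. The equality of the integrals forces $w=0$. So $\psi=\mathrm{id}$ and $c=c'$. ∎

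## 6. Uniformity near the main component

**Lemma 10.** *Let $c\in M$ and $\operatorname{Re}\tau\ge2$. In the mating of $f_c$ with $f_{t(\tau)}$:*

1. *If $z$ is a repelling point of $f_c$ with period $k$ and rotation number $p/q$, then the multiplier of $h(z)$ has a logarithm within $Ck/q$ of $2\pi ip/q$. Here $C$ depends only on $d$.*
2. *The multiplier of $h(\beta_c)$ has a logarithm of modulus at most $1/\operatorname{Re}\tau$.*

*Proof.* (1) By (4), the map $s\mapsto\xi_\tau(e^{s/\tau})$ sends the half-strip $\{\operatorname{Re}s<0,\ |\operatorname{Im}s|<1\}$ holomorphically into $U_{t(\tau)}$. It sends $-1$ and $-2$ to the critical value and its image. These two points are therefore at bounded hyperbolic distance.

The Blaschke model is $B(z)=m(z^d)$ with $m\in\operatorname{Aut}\mathbb D$. In it, that distance equals the distance from $0$ to $m(0)^d$. So $|m(0)|$ is bounded away from $1$, and $|B'|\le C$ on the circle. Apply (T4).

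(2) For $c=c_*$ the multiplier is $1$. Otherwise $h(\beta_c)$ is repelling. The map $s\mapsto\zeta\xi_\tau(e^{s/\tau})$ embeds the strip $0<\operatorname{Im}s<2\pi\operatorname{Re}\tau$ in the basin, and conjugates $s\mapsto s-1$ to the mating.

Use the admissible map $\theta_\tau u_1$. Then the central line of the strip is sent to the $h$-image of a tail of the ray of angle $0$. Backward orbits on this line converge to $h(\beta_c)$. So do all backward orbits in the strip, since they stay at bounded hyperbolic distance from these.

An annulus of modulus $2\pi\operatorname{Re}\tau$ thus embeds in the quotient torus at $h(\beta_c)$, in the class of some logarithm $L$ of the multiplier. The length–area inequality gives $2\pi\operatorname{Re}\tau\le2\pi\operatorname{Re}L/|L|^2$. ∎

**Lemma 11.** *Let $c_n\in M$ tend to $c_\infty\in\overline H$. Along a subsequence there are $k\ge1$, $\rho\in\overline{\mathbb D}$ and points $z_n$ of exact period $k$ for $f_{c_n}$ such that the multiplier of $h(z_n)$ tends to $\rho$, uniformly in $\operatorname{Re}\tau\ge2$. Moreover $z_n\ne\beta_{c_n}$ unless $c_n=c_*$.*

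*Proof.* We pass to subsequences freely. By Lemmas 4 and 10, it suffices to find $z_n$ of fixed period that are either non-repelling, or repelling with rotation numbers whose denominators tend to infinity.

If $c_n\in\overline H$, take the non-repelling fixed point. Otherwise let $\alpha_n$ be a fixed point with nonzero rotation number. We are done unless its rays have fixed angles, of some period $q\ge2$.

For $c_\infty$ these rays cannot land at a repelling point. By (T5), that point would be $\lim\alpha_n$, a fixed point with nonzero rotation number, contrary to Lemma 2. So they land on the unique non-repelling cycle of $f_{c_\infty}$. This is a fixed point $\alpha_\infty$, and its multiplier is a primitive $q$-th root of unity.

Now $\alpha_\infty$ is a multiple fixed point of $f^q_{c_\infty}$, and all fixed points of $f_{c_n}$ are repelling. Hence $f_{c_n}$ has points $z_n\to\alpha_\infty$ of exact period $q$. We are done unless $z_n$ is repelling and receives a periodic ray of fixed angle $\theta$.

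In that case, by (T5) again, the ray of angle $\theta$ for $c_\infty$ lands at $\alpha_\infty$. The rays there form one cycle, so $\theta$ is one of the angles landing at $\alpha_n$. This contradicts $z_n\ne\alpha_n$. ∎

**Proposition 12.** *As $\operatorname{Re}\tau\to\infty$, the maps $a_\tau$ converge uniformly on $M$, in the spherical metric, to a continuous map $\Phi$.*

*Proof.* Suppose the uniform Cauchy condition fails. Then there are $c_n\to c_\infty$ and $T_n\to\infty$ such that the closures of the connected sets $\{a_\tau(c_n):\operatorname{Re}\tau\ge T_n\}$ converge to a nondegenerate continuum $Z$. By (6), $c_\infty\in\overline H$. Take $k,\rho,z_n$ from Lemma 11.

Let $b^2\in Z\setminus\{0,\infty\}$. Then $g_{1,b}$ is a limit of matings $g_n=g_{\lambda_n,b_n}$ of the maps $f_{c_n}$, with $\lambda_n\to1$ horocyclically. Since $b\ne0$, the point $\infty$ is a fixed point of $g_{1,b}^k$ of multiplicity exactly two. So at most one finite fixed point of $g_n^k$, counted with multiplicity, tends to $\infty$.

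If $k\ge2$, the cycle of $h(z_n)$ therefore stays bounded. If $k=1$, then along a subsequence either $h(z_n)$ stays bounded, or $\rho=1$ and $h(\beta_{c_n})$ stays bounded. The multiplier of $h(\beta_{c_n})$ tends to $1$ by Lemma 10. In all cases, $g_{1,b}^k$ has a finite fixed point of multiplier $\rho$.

The set of $b$ with this property is constructible, so it is finite or cofinite. It is bounded, because for $b^2\notin M_1$ all finite cycles are repelling. So it is finite. Hence $Z$ is finite, a contradiction. ∎

**Lemma 13.** *$\Phi$ maps $\overline H$ bijectively onto the set consisting of $0$ and the $b^2$ for which $g_{1,b}$ has a non-repelling finite fixed point. This set lies in $M_1$, and $\Phi(c_*)=0$.*

*Proof.* Let $Y=\{w^2\in\widehat{\mathbb C}:|R'(w)|\le1\}$. Put $j(w^2)=(w-R(w))^2$, so that $j(\infty)=0$. A finite $w$ is fixed by $g_{1,w-R(w)}$, with multiplier $R'(w)$.

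By the Fatou–Shishikura inequality, $g_{1,b}$ has at most one non-repelling finite fixed point, and it has none if $b=0$. So $j$ is a homeomorphism from $Y$ onto the stated subset of $M_1$.

For $c\in\overline H$ let $\rho(c)$ be the multiplier of the non-repelling fixed point. In the mating $g_{\lambda,b}$, this point solves $R'(w)=\lambda\rho(c)$. If $\rho(c)\ne1$, it follows that $\Phi(c)=j(w^2)$ with $R'(w)=\rho(c)$. By continuity this holds on all of $\overline H$. Thus $j^{-1}\Phi:\overline H\to Y$ is continuous and preserves multipliers.

The parametrization $c=y-y^d$, $\rho=dy^{d-1}$ shows that $\rho:\overline H\to\overline{\mathbb D}$ has degree $d-1$. It has one point over $0$ and is a covering elsewhere.

The same holds for $R':Y\to\overline{\mathbb D}$. Indeed, substituting $w=\coth s$ gives

$$1/R'(w)=Q(x)^2/d^2,\qquad x^2=\frac{w^2}{w^2-1},\qquad Q(\cosh s)=\frac{\sinh ds}{\sinh s}.$$

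Here $Q$ is the Chebyshev polynomial of the second kind of degree $d-1$. The zeros of $QQ'$ lie in $(-1,1)$, where $|Q|<d$. So $1/R'$ is a polynomial of degree $d-1$ in $x^2$, with all finite critical values in $\mathbb D$.

A morphism between connected coverings of the same finite degree is bijective. So $j^{-1}\Phi$ is bijective. The preimage of $0$ has $\rho=1$. By Proposition 8, applied to parabolic parameters, it must be $c_*$. ∎

## 7. Proof of the Theorem

By Propositions 8 and 12 and Lemma 13, $\Phi$ is a continuous map $M\to M_1$. The convergence $a_\tau\to\Phi$ is therefore uniform in the Euclidean metric. By Lemma 4, $\Phi$ is holomorphic in the interior.

**Injectivity.** Let $c\notin\overline H$ and $b^2=\Phi(c)$. We claim that all finite fixed points of $g_{1,b}$ are repelling.

Every small neighbourhood of a non-repelling fixed point contains the whole forward orbit of some other point; in the irrational case this is [PM]. Such an orbit lies in $K(g_{1,b})$. By (C), $f_c$ would have such orbits near one of its fixed points, which are all repelling. This proves the claim.

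Also $b\ne0$, so $\Phi(c)\notin\Phi(\overline H)$. Together with Proposition 9 and Lemma 13, this shows that $\Phi$ is injective.

**Part (B).** Consider the embeddings $c\mapsto-X(c,t)/t$ for $t\in[0,c_*)$. They start at the identity. By (2), as $t\to c_*$ they converge uniformly to the composition of $\Phi$ with an invertible complex affine map. This gives an isotopy of the continuum $M$, and (T6) applies.

**Surjectivity.** Let $b_0^2\in M_1\setminus\Phi(M)$, and let $D$ be a small disc about $b_0$. By uniform convergence, $b^2\notin M_\lambda$ for all $b\in D$ and all real $\lambda<1$ near $1$.

Choose a repelling cycle of $g_{1,b_0}$ of period at least three, and continue it holomorphically in $(\lambda,b)$, shrinking $D$ if necessary. For the parameters just described, both critical orbits avoid this cycle. By Montel's theorem, the functions $b\mapsto g_{\lambda,b}^n(\pm1)$, indexed by $n$ and $\lambda$, form a normal family on $D$. So do their limits $b\mapsto g_{1,b}^n(\pm1)$.

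Hence the family $g_{1,b}$ is $J$-stable on $D$, and all its Julia sets there are connected. Thus $M_1\setminus\Phi(M)$ is open. It is also bounded and relatively closed in $\mathbb C\setminus\Phi(M)$, which is connected by (B). So it is empty. This proves **(A)**.

**Part (C).** For $c\neq c_*$ this is Proposition 8. For $c=c_*$ we have $b=0$, and both filled Julia sets are closed Jordan discs. Their interiors are parabolic basins containing a single critical point, of local degree $d$. They are conformally conjugate, by lifting Fatou coordinates. The theorems of Carathéodory and Schoenflies extend this conjugacy to a homeomorphism of the sphere.

**Part (D).** The first estimate is (6).

For $c\ne c'$, the function $\tau\mapsto a_\tau(c)-a_\tau(c')$ is holomorphic and nonvanishing. It is uniformly bounded on some half-plane $\operatorname{Re}\tau>T_0$. At $\tau=2T_0$ its modulus is at most $C|c-c'|^\gamma$, by the $\lambda$-lemma. Harnack's inequality gives

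$$|a_T(c)-a_T(c')|\le C|c-c'|^{\gamma/T}\qquad(T\ge2T_0).$$

For small $|c-c'|$, take $T=\sqrt{\log(1/|c-c'|)}$ and use (6). This gives the second estimate.

For the lower bound, let $f^k_{c_0}(0)=\beta_{c_0}$. Such $c_0$ are dense in $\partial M$ by Montel's theorem. Choose a repelling periodic point $z_0\neq\beta_{c_0}$ in a linearizing neighbourhood of $\beta_{c_0}$. Let $z_n$ be its $n$-th preimage under the local inverse branch at $\beta_{c_0}$. Continue these points holomorphically in $c$.

By Rouché's theorem, for large $n$ there are $c_n\in M$ with

$$f_{c_n}^k(0)=z_n(c_n),\qquad |c_n-c_0|\le Ce^{-\gamma n}.$$

Choose $b_n^2=\Phi(c_n)$ so that $0$ corresponds to the critical point $-1$. Then $b_n\to b_0\ne0$.

For $b$ near $b_0$, we have $|g_{1,b}(w)|\ge|w|-C$ for all $w$, and the finite periodic points of a given period are uniformly bounded. The point $g^k_{1,b_n}(-1)$ reaches such a periodic point in $n$ steps, so its modulus is at most $Cn$.

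The holomorphic function $b\mapsto1/g_{1,b}^k(-1)$ vanishes at $b_0$. Hence $|b_n-b_0|\ge1/(Cn)$, and

$$|\Phi(c_n)-\Phi(c_0)|\ge\frac1{C\log(1/|c_n-c_0|)} .$$

In particular, in every degree, $\Phi$ has no quasiconformal extension near any point of $\partial M$.

**Part (E).** Sufficiency follows from (A). Conversely, suppose that $\operatorname{Re}\frac1{1-\lambda_n}\le C_0$ along a subsequence.

The holomorphic index of $g_{1,b}$ at $\infty$ is $I=1-(d^2-1)/(3a)$. Choose $a=b^2<0$ with $I>C_0+1$. The symmetry $w\mapsto-\bar w$ puts both critical points in the basin of $\infty$, so $a\notin M_1$.

The map $g_{\lambda_n,b}$ has a second fixed point near $\infty$. Its multiplier $\rho_n$ satisfies

$$\frac1{1-\rho_n}+\frac1{1-\lambda_n}\to I.$$

For large $n$ this gives $\operatorname{Re}\frac1{1-\rho_n}>\frac12$, that is, $|\rho_n|<1$. This fixed point attracts a critical point, so $a\in M_{\lambda_n}$. Hence $M_{\lambda_n}\not\to M_1$.

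**Agreement with [PR].** Let $d=2$, and let $\Phi^1$ be the Petersen–Roesch map, written in the coordinate $a$. It is holomorphic in the interior of $M$, being given there by the multiplier or by straightening.

Let $c$ be the centre of a hyperbolic component, and let $\Phi^1(c)=\Phi(c')$. Then $f_c$ and $f_{c'}$ are conjugate on their filled Julia sets by an orientation-preserving homeomorphism of the sphere. They have the same Hubbard tree, so $c=c'$. Centres accumulate on all of $\partial M$, so $\Phi^1=\Phi$ on $\partial M$. By the maximum principle they agree on $M$. ∎

## References

* [AIM] K. Astala, T. Iwaniec, G. Martin, *Elliptic Partial Differential Equations and Quasiconformal Mappings in the Plane*, Princeton, 2009.
* [CT] G. Cui, L. Tan, *Hyperbolic-parabolic deformations of rational maps*, arXiv:1501.01385.
* [Da] G. David, *Solutions de l'équation de Beltrami avec $\|\mu\|_\infty=1$*, Ann. Acad. Sci. Fenn. 13 (1988).
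* [DH] A. Douady, J. Hubbard, *On the dynamics of polynomial-like mappings*, Ann. Sci. ENS 18 (1985).
* [DL] D. Dudko, M. Lyubich, *Uniform a priori bounds for neutral renormalization*, arXiv:2210.09280.
* [DLZ] D. Dudko, Y. Luo, R. Zhang, *Multicritical pseudo-Siegel bounds and the optimality of the Brjuno condition for all neutral polynomials*, arXiv:2610.37468.
* [EM] C. Earle, C. McMullen, *Quasiconformal isotopies*, in Holomorphic Functions and Moduli I, Springer, 1988.
* [EMS] D. Eberlein, S. Mukherjee, D. Schleicher, *Rational parameter rays of the Multibrot sets*, arXiv:1410.6729.
* [Ha] P. Haïssinsky, *Chirurgie parabolique*, C. R. Acad. Sci. Paris 327 (1998).
* [LLM] Y. Luo, M. Lyubich, S. Mukherjee, *A general dynamical theory of Schwarz reflections, B-involutions, and algebraic correspondences*, preprint, 2024.
* [LMM] Y. Luo, M. Mj, S. Mukherjee, *Mateability of Fuchsian lattices with polynomials, and failure of algebraicity*, arXiv:2611.25006.
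* [Mi] J. Milnor, *On rational maps with two critical points*, Experiment. Math. 9 (2000).
* [OT] L. Oversteegen, E. Tymchatyn, *Extending isotopies of planar continua*, Ann. of Math. 172 (2010).
* [Pe] C. L. Petersen, *On the Pommerenke–Levin–Yoccoz inequality*, Ergodic Theory Dynam. Systems 13 (1993).
* [PM] R. Pérez-Marco, *Fixed points and circle maps*, Acta Math. 179 (1997).
* [PR] C. L. Petersen, P. Roesch, *The Parabolic Mandelbrot Set*, arXiv:2107.09407.
* [Tu] P. Tukia, *Compactness properties of $\mu$-homeomorphisms*, Ann. Acad. Sci. Fenn. 16 (1991).
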